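\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hh}{\hat h}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[A uniform dynamical Mordell-Lang theorem]{A uniform dynamical Mordell-Lang theorem for curves under split polynomial maps}
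\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\ldots,f_n$ be disintegrated polynomials of degree at most $d$ over a field of characteristic $0$, and let $C\subset\bA^n$ be a curve of degree at most $D$. We prove that the times at which an orbit of $f_1\times\cdots\times f_n$ visits $C$ form at most $c(d,D,n)$ arithmetic progressions, singletons included. The bound is independent of the field, the coefficients and the starting point. More generally, we describe with the same uniformity the intersection of $C$ with a product of $n$ orbits. In particular, orbits of two disintegrated polynomials without a common iterate share a number of points bounded in terms of the degrees. The proof combines a bound for points of small height, an exponential gap principle, an effective bound for integral points, and a specialization argument.
\end{abstract}

\maketitle

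\section{Introduction}
We work over an algebraically closed field $K$ of characteristic $0$, and we put $\N=\{1,2,\ldots\}$ and $\N_0=\N\cup\{0\}$. The $m$-th iterate of a map $f$ is written $f^{\circ m}$, and $\cO_f(\alpha)=\{f^{\circ m}(\alpha): m\in\N_0\}$. The power maps $x^\delta$, the Chebyshev maps $\pm T_\delta$ and their linear conjugates come from the multiplicative group. All other polynomials of degree at least $2$ are called \emph{disintegrated}, after Medvedev and Scanlon \cite{MS}.

Let $f_1,\ldots,f_n\in K[x]$ be disintegrated and let $\varphi=f_1\times\cdots\times f_n$. For $\mathbf a\in\N^n$ put $\varphi^{\mathbf a}=f_1^{\circ a_1}\times\cdots\times f_n^{\circ a_n}$. A curve $C\subset\bA^n_K$ is \emph{transverse} if it is irreducible and no coordinate is constant on it. We call it \emph{invariant} if $\varphi^{\mathbf a}(C)=C$ for some $\mathbf a\in\N^n$. Our main result is the following:

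\begin{theorem}\label{thm:main}
For all $d,D,n\in\N$ there is a constant $c=c(d,D,n)$ with the following property. Let $f_1,\ldots,f_n\in K[x]$ be disintegrated of degree at most $d$, let $C\subset\bA^n_K$ be a transverse curve of degree at most $D$, and let
$$\Gamma=\cO_{f_1}(\alpha_1)\times\cdots\times\cO_{f_n}(\alpha_n)$$
with arbitrary $\alpha_1,\ldots,\alpha_n\in K$.
\begin{itemize}
\item[(a)] If $C$ is not invariant, then $|C\cap\Gamma|\le c$.
\item[(b)] If $C$ is invariant, then $\varphi^{\mathbf a}(C)=C$ for some $\mathbf a\in\N^n$ with entries at most $c$, and $C\cap\Gamma$ is a union of at most $c$ orbits of $\varphi^{\mathbf a}$.
\end{itemize}
\end{theorem}

The degrees of the $f_i$ need not be equal. The diagonal of $\bA^2$ is invariant exactly when $f_1$ and $f_2$ have a common iterate, so we obtain:

\begin{corollary}\label{cor:orbits}
If $f,g\in K[x]$ are disintegrated of degree at most $d$ and have no common iterate, then $|\cO_f(\alpha)\cap\cO_g(\beta)|\le c(d,1,2)$ for all $\alpha,\beta\in K$.
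\end{corollary}

Some hypothesis on $f$ and $g$ is needed: under both $x^2$ and $x^3$, the orbit of a primitive $5^k$-th root of unity consists of all such roots.

Our second theorem is a uniform version of the Dynamical Mordell-Lang Conjecture for these maps and curves. We allow an arithmetic progression $\{a+bk:k\in\N_0\}$ to have $b=0$, so the theorem also bounds the number of isolated visits.

\begin{theorem}\label{thm:DML}
For all $d,D,n\in\N$ there is a constant $c'=c'(d,D,n)$ with the following property. Let $f_1,\ldots,f_n\in K[x]$ be disintegrated of degree at most $d$, let $C\subset\bA^n_K$ be any curve of degree at most $D$, and let $\alpha\in\bA^n(K)$. Then $\{m\in\N_0:\varphi^{\circ m}(\alpha)\in C\}$ is a union of at most $c'$ arithmetic progressions.
\end{theorem}

Ghioca, Tucker and Zieve \cite{GTZ1,GTZ2} proved that the intersection in Corollary~\ref{cor:orbits} is finite. That finitely many progressions suffice in Theorem~\ref{thm:DML} is due to Xie \cite{Xie} for $K=\Qbar$, and to Ghioca and Nguyen \cite{GN} in general. The paper \cite{GN}, which is our starting point, also bounds the periods of periodic subvarieties with non-constant projections in terms of $d$ and $n$. The finiteness statements have recently been extended to rational functions by Xie, Yang and Zheng \cite{XYZ}, Mishra (see \cite[Theorem~1(5)]{GmA1}) and Pakovich \cite{Pak}.

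Uniformity is a different matter, since Siegel's theorem, Faltings' theorem and $p$-adic interpolation give bounds that depend on a field of definition or on a prime. Bell, Ghioca and Satriano \cite[Conjecture~1.2]{BGS} conjectured that, for a fixed map and a fixed orbit, finite intersections with the fibres of a morphism are uniformly bounded, and they proved this for \'etale maps. Theorem~\ref{thm:DML} confirms their conjecture for $\varphi$ and fibres of dimension at most one, with a bound that is also uniform in the orbit and the map. Uniform bounds for certain monomial maps are given in \cite{OS}. Theorem~\ref{thm:main} is a dynamical counterpart of the uniform Mordell-Lang theorems for tori \cite{ESS} and for curves in their Jacobians \cite{DGH,Kuh}. We do not treat subvarieties of higher dimension or rational functions.

The proof plays two estimates against each other. After boundedly many visits of small height, the times of the visits grow like a tower of exponentials. On the other hand, a dimension count lets us specialize all the data, keeping a long run of visits, so that the complexity of the data is controlled by the time at which the run begins. An effective height bound then limits the time at which the run ends by a tower of fixed height.

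Section~\ref{sec:plane} states the key theorem on plane curves and the three propositions behind it. Sections~\ref{sec:special} and~\ref{sec:heights} contain the geometric and Diophantine tools. The propositions and the key theorem are proved in Sections~\ref{sec:small}--\ref{sec:key}, and the last two sections deduce Theorems~\ref{thm:main} and~\ref{thm:DML}.

\section{Uniform bounds for plane curves}\label{sec:plane}
Fix $d$ and $D$. Unless we say otherwise, constants, including those implied by $\ll$, $\asymp$ and $O(\cdot)$, depend only on $d$ and $D$. The letter $c$ denotes such a constant and may change from line to line. After a linear conjugation, any polynomial of degree at least $2$ is monic and \emph{centered}, meaning that its second coefficient vanishes.

\begin{definition}
A \emph{triple} $(f,g,C)$ consists of monic centered disintegrated polynomials $f,g$ of degrees $d_1,d_2\le d$ and a transverse curve $C=\{F(x,y)=0\}$ of degree at most $D$, with $F$ irreducible. The triple, or the curve $C$, is \emph{special} if $C$ is preperiodic under $f^{\circ a}\times g^{\circ b}$ for some $a,b\in\N$.
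\end{definition}

\begin{theorem}\label{thm:key}
There is a constant $c$ such that $|C\cap(\cO_f(\alpha)\times\cO_g(\beta))|\le c$ for every non-special triple and all $\alpha,\beta\in K$.
\end{theorem}

Let $h$ be the absolute logarithmic Weil height, and let $\hh_f,\hh_g$ be the canonical heights. The height of a polynomial is the projective height of its coefficients. For a triple over $\Qbar$ put
$$H=1+h(f)+h(g)+h(F).$$
Then $\hh_f$ and $\hh_g$ differ from $h$ by $O(H)$, and the equation $F=0$ gives
\begin{equation}\label{eq:compare}
\hh_f(x)+H\asymp\hh_g(y)+H\qquad\text{for }(x,y)\in C(\Qbar).
\end{equation}
A \emph{tower function} is a finite iterate of the exponential function. Theorem~\ref{thm:key} will follow from the next three results.

\begin{proposition}\label{prop:small}
There are $\epsilon>0$ and $c_1$ such that, for every non-special triple over $\Qbar$, at most $c_1$ points of $C(\Qbar)$ satisfy $\hh_f(x)+\hh_g(y)\le\epsilon H$.
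\end{proposition}

\begin{proposition}\label{prop:gap}
There are $L$ and $c_2$ with the following property. Let $(f,g,C)$ be a non-special triple over $\Qbar$ and let $\alpha,\beta\in\Qbar$. If $(f^{\circ m_i}(\alpha),g^{\circ n_i}(\beta))\in C$ for $0\le i\le L$, where $m_0<\cdots<m_L$, then
$$\hh_f(f^{\circ m_0}(\alpha))\le c_2(m_L-m_0)^3H.$$
\end{proposition}

\begin{proposition}\label{prop:effective}
There is a tower function $E$, depending only on $d$ and $D$, with the following property. Let $(f,g,C)$ be a triple with $C$ not invariant. Suppose that $\alpha$, $\beta$ and the coefficients of $f,g,F$ have height at most $X$ and generate a number field of degree at most $X$. Then every point of $C\cap(\cO_f(\alpha)\times\cO_g(\beta))$ has height at most $E(X)$.
\end{proposition}

Proposition~\ref{prop:small} is a uniform Bogomolov statement. After work of DeMarco, Krieger and Ye \cite{DKY} and of Mavraki and Schmidt \cite{MaSc}, results of this kind were proved for rational maps by Gong and Yap \cite{GY} for the diagonal, and by Ji and Yap \cite{JY} for maps of equal degree. We need arbitrary curves and unequal degrees, so we give a direct proof for polynomials.

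\section{Results on special curves}\label{sec:special}
Each statement in this section involves finitely many elements of $K$, so we may take $K=\C$. The triples form a constructible set. We use the following compactness principle: a constructible set over $\C$ that is covered by countably many constructible sets is covered by finitely many of them.

The B\"ottcher series of $f$ is the unique $B_f\in x+K[[1/x]]$ with $B_f\circ f=B_f^{d_1}$. Its coefficients are polynomials over $\Q$ in those of $f$. Let $Y$ be the smooth projective model of $C$. If $Q\in Y$ is a common pole of $x$ and $y$, of orders $p$ and $q$ respectively, then
$$u_Q=B_g(y)^p/B_f(x)^q$$
is a unit of the completed local ring at $Q$. Put $j(Q)=\ord_Q(u_Q-u_Q(Q))\in\N\cup\{\infty\}$.

\begin{theorem}[Saleh-Yap]\label{thm:SY}
If $j(Q)=\infty$ for some common pole $Q$, then $C$ is special.
\end{theorem}
\begin{proof}
In a suitable local parameter $z$ we have $B_f(x)=\theta z^{-p}$ and $B_g(y)=z^{-q}$ with $\theta\in\C^*$. This is the hypothesis of \cite[Theorem~3.1]{SY}, which concludes that $C$ is preperiodic under some $f^{\circ a}\times g^{\circ b}$.
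\end{proof}

\begin{lemma}\label{lem:special}
There are constants $j_0$ and $c$ such that the following hold for every triple.
\begin{itemize}
\item[(a)] If $C$ is not special, then $j(Q)\le j_0$ at every common pole $Q$.
\item[(b)] If $C$ is special, there are $a,b\le c$ in $\N$ such that $\Phi=f^{\circ a}\times g^{\circ b}$ satisfies $\Phi^{\circ2}(C)=\Phi(C)$. If $C$ is invariant, then $\Phi(C)=C$.
\end{itemize}
In particular, the special triples and the invariant triples form constructible sets defined over $\Q$.
\end{lemma}
\begin{proof}
We first prove the converse of Theorem~\ref{thm:SY}. Suppose that $f^{\circ a}\times g^{\circ b}$ preserves $C$. It induces a self-map $\pi$ of $Y$ of degree $\delta=d_1^a=d_2^b$, under which the poles of $x$ and $y$ form a totally invariant set. Hence $Y=\bP^1$ and this set has at most two points. If it had two, then $\pi$ would be conjugate to $z^{\pm\delta}$, and its quotient $f^{\circ a}$ would not be disintegrated (see \cite{Mil}). So $x$ and $y$ have a single pole $Q$. Now $u_Q\circ\pi=u_Q^\delta$ gives $\delta j(Q)=j(Q)$, so $j(Q)=\infty$. Pulling back, we find that every special curve has a common pole with $j(Q)=\infty$.

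Let $\mathcal A_j$ be the set of triples with $j(Q)\le j$ at all common poles. Let $\mathcal B_k$ be the set of triples with $\Phi^{\circ2}(C)=\Phi(C)$ for some $a,b\le k$. These sets are constructible, and by Theorem~\ref{thm:SY} they cover the set of triples. So one $\mathcal A_{j_0}$ and one $\mathcal B_c$ already cover it. The first contains no special triple and the second contains only special triples. This gives (a) and the first part of (b).

Finally, if $f^{\circ a'}\times g^{\circ b'}$ preserves $C$, then $d_1^{a'}=d_2^{b'}$ as well as $d_1^a=d_2^b$. So this map has a common iterate with $\Phi$, and $C=\Phi(C)$.
\end{proof}

An irreducible affine curve is \emph{hyperbolic} if its normalization is neither $\bA^1$ nor $\Gm$. A finite cover of a hyperbolic curve is hyperbolic. We need three facts from Ritt's theory; all letters denote non-constant polynomials and $f$ is disintegrated.
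\begin{itemize}
\item[(R1)] If $U\circ V=U'\circ V'$, then $U$ and $U'$ have a common left factor of degree $\gcd(\deg U,\deg U')$. This is Engstrom's theorem; see \cite[Lemma~3.1]{GN}.
\item[(R2)] If $f^{\circ4}\circ V=U\circ W$, where $\deg U=\deg V$ is prime to $\deg f$, then $\deg U\le(\deg f)^4$. Indeed, $f^{\circ4}$ is not linearly equivalent to a power or Chebyshev polynomial \cite[Lemma~3.5]{GN}. So by Ritt's second theorem it is linearly equivalent to $x^sP(x)^{\deg U}$ with $P$ non-constant.
\item[(R3)] Every left factor of an iterate of $f$ has the form $f^{\circ m}\circ A$, with $\deg A$ bounded in terms of $\deg f$ \cite[Theorem~1.4]{ZM}.
\end{itemize}
The next lemma follows the strategy of \cite{GTZ2}.

\begin{lemma}\label{lem:hyperbolic}
There is a constant $k_0$ such that, if $C$ is not invariant, every component of $(f^{\circ k_0}\times g^{\circ k_0})^{-1}(C)$ is hyperbolic.
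\end{lemma}
\begin{proof}
By compactness and Lemma~\ref{lem:special}, it suffices to find $k_0$ for a single triple. Suppose there is none. By K\"onig's lemma, an algebraic closure of $\C(C)$ contains sequences $x=x_0,x_1,\ldots$ and $y=y_0,y_1,\ldots$ with $f(x_{i+1})=x_i$ and $g(y_{j+1})=y_j$, such that the normalization $Z_{ij}$ of the curve with generic point $(x_i,y_j)$ is never hyperbolic.

Fix $j$. The degree $[\C(x_i,y_j):\C(x_i)]$ is non-increasing in $i$. Choose any $i$ for which it has reached its final value $p$. Then $Z_{i+r,j}\to Z_{ij}$ has degree $d_1^r$ for every $r$.

Suppose that $Z_{ij}\cong\Gm$. Then $Z_{i+r,j}\to Z_{ij}$ is a finite self-map of $\Gm$, hence Galois. Choose a deck transformation $\sigma$ that moves $x_{i+1}$. The curve with generic point $(x_{i+r},\sigma x_{i+r})$ has degree at most $2p$, and $f\times f$ needs exactly $r$ steps to carry it to the diagonal. For large $r$ this contradicts Lemma~\ref{lem:special}(b).

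So $Z_{ij}\cong\bA^1$ for all large $i$, hence for all $i$, and all the maps in question are polynomials. Keep $i$ as above. Since $Z_{i+4,j}$ is the full normalized fibre product of $x_i$ and $f^{\circ 4}$ and has one point at infinity, $p$ is prime to $d_1$. Thus $p\le d_1^4$ by (R2).

The polynomial $x_0$ on $Z_{0j}$ is a left factor of the polynomial $f^{\circ i}\circ x_i$ on $Z_{ij}$. By (R1) it is a left factor of $f^{\circ i}$ composed with a polynomial of degree at most $p$. By (R3), $x_0=f^{\circ m}(x')$, where $x'$ is a polynomial of bounded degree on $Z_{0j}$. Also $y_j$ has degree at most $D$ on $Z_{0j}$. Hence the curve $C_j$ with generic point $(x',y_j)$ has bounded degree and normalization $Z_{0j}$, and $(f^{\circ m}\times g^{\circ j})(C_j)=C$.

As $j\to\infty$, the degree $e$ of $Z_{0j}\to Z_{00}$ tends to infinity, and so does $m$. Let $Q'$ and $Q$ be the points at infinity of $C_j$ and $C$. The units $u_{Q'}$ and $u_Q$ have a common power, so $j(Q')\ge e$. By Lemma~\ref{lem:special}, for large $j$ the curve $C_j$ is special, and $(f^{\circ a}\times g^{\circ b})(C_j)$ is invariant for some $a\le m$ and $b\le j$. Its image $C$ under $f^{\circ(m-a)}\times g^{\circ(j-b)}$ is then invariant too, a contradiction.
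\end{proof}

\section{Results on heights and integral points}\label{sec:heights}
For a place $v$ of a number field $\cK$, let $|\cdot|_v$ extend a standard absolute value of $\Q$, and put $n_v=[\cK_v:\Q_v]/[\cK:\Q]$. Put $\one_v=1$ if $v$ is archimedean and $\one_v=0$ otherwise. Sums weighted by $n_v$ do not change when $\cK$ is enlarged. In this section $E$ denotes an absolute tower function, which may change from line to line.

\subsection{Standard estimates}
\begin{lemma}\label{lem:QE}
Let $W$ be a constructible set defined by a first order formula of length at most $T$ in the language of rings, with parameters in $\cK$ of height at most $H$, where $H\ge1$. Then every irreducible component of $W$ of maximal dimension contains a point of degree at most $E(T)$ over $\cK$ and of height at most $E(T)H$.
\end{lemma}
\begin{proof}
Apply effective quantifier elimination \cite{CG,Hei}, treating the parameters as variables. This bounds the degrees of the closure and of the boundary of $W$. So some affine subspace, defined by equations with integer coefficients at most $E(T)$, meets $W$ in a finite set containing a point of the given component. Eliminating again, we find that the coordinates of this point are roots of non-zero polynomials over $\cK$ of degree at most $E(T)$ and height at most $E(T)H$.
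\end{proof}

The lemma applies to the usual constructions on a plane curve: components, truncated Puiseux expansions, bases of Riemann-Roch spaces $\cL(\cdot)$, and minimal polynomials. We use it for these without further comment.

We also use the absolute form of Siegel's lemma \cite[Lemme~4.7]{DP}. A system of $m<n$ homogeneous linear equations of height at most $B$ has a non-zero solution in $\Qbar^n$ of projective height at most
\begin{equation}\label{eq:siegel}
\frac{m}{n-m}(B+\log n)+\log n+1.
\end{equation}

Let $Y$ be the smooth projective model of a plane curve, of genus $\fg$, and let $\Sigma\subset Y(\cK)$ be finite and non-empty. For $Q\in\Sigma$ choose $\psi_Q\in\cK(Y)$ whose only pole is $Q$, of order $2\fg+1$. For $P\notin\Sigma$ put
$$\lambda_{Q,v}(P)=\frac{\log^+|\psi_Q(P)|_v}{2\fg+1},\qquad h_Q(P)=\sum_vn_v\lambda_{Q,v}(P).$$
The following is a form of Weil's decomposition theorem.

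\begin{lemma}\label{lem:Weil}
Let $\phi\in\cK(Y)^*$. Suppose that $|\Sigma|\le T$, and that the curve, the $\psi_Q$ and $\phi$ are given by polynomials of degree at most $T$ with coefficients of height at most $H$, where $H\ge1$. There are $c_v\ge0$ with $\sum n_vc_v\le E(T)H$ such that the following hold for all $P\in Y(\Qbar)\setminus\Sigma$.
\begin{itemize}
\item[(a)] At most one $Q\in\Sigma$ has $\lambda_{Q,v}(P)>c_v$. For such a $Q$,
$$\bigl|\log|\phi(P)|_v+\ord_Q(\phi)\lambda_{Q,v}(P)\bigr|\le c_v.$$
\item[(b)] If $\phi$ is regular outside $\Sigma$, then
$$\log|\phi(P)|_v\le c_v-\sum_{Q\in\Sigma}\ord_Q(\phi)\lambda_{Q,v}(P).$$
\item[(c)] For $Q,Q'\in\Sigma$ and $l\in\N$, we have $l\,h_{Q'}(P)\le(l+\fg)h_Q(P)+E(T+l)H$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\phi^N+a_1\phi^{N-1}+\cdots+a_N=0$ be the characteristic equation of $\phi$ over $\cK(\psi_Q)$, where $N=2\fg+1$. As $Q$ is the only pole of $\psi_Q$, the rational function $a_i$ has order at least $i\ord_Q(\phi)/N$ at infinity. This gives the upper bound for $\log|\phi(P)|_v$ in (a) once $|\psi_Q(P)|_v$ is large. The same bound for $1/\phi$ and for the other $\psi_{Q'}$ gives the rest of (a).

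If some $\lambda_{Q,v}(P)$ is large, then (b) follows from (a) after enlarging $c_v$. Otherwise it follows from the integrality of $\phi$ over $\cK[\sum\psi_Q]$.

For (c), apply (b) and the product formula to a non-zero element of $\cL((l+\fg)Q-lQ')$. The zeros of this element have height at most $E(T+l)H$, so they satisfy (c) as well.
\end{proof}

\subsection{An effective bound for integral points}
\begin{theorem}\label{thm:integral}
Let $Z\subset\bA^2$ be a hyperbolic curve over a number field $\cK$, and let $S$ be a finite set of places containing the archimedean ones. Let $X$ bound the degree and height of $Z$, the degree and absolute discriminant of $\cK$, and the primes below $S$. Then every $S$-integral point of $Z(\cK)$ has height at most $E(X)$.
\end{theorem}

In genus at most one such bounds come from Baker's method \cite{BC}. The argument below adapts Bombieri's use of the Thue-Siegel principle and the box principle \cite{Bom}, with a divisor of degree zero in the role of a unit. Theorem~\ref{thm:integral} serves here as a tool, and we claim no priority for it or for this device. We begin with a variant of Dyson's lemma (compare \cite{Voj}).

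Fix a real number $w\ge1$. For $\Theta\in\Qbar(Y)[z]$ and $\zeta\in\Qbar$, write $\Theta=\sum\chi_k(z-\zeta)^k$. The \emph{index} of $\Theta$ at $(Q,\zeta)$ is $\min_k(\ord_Q\chi_k+k/w)$. It is additive on products.

\begin{lemma}\label{lem:Dyson}
Let $Q_0,Q_\infty,Q,Q'\in Y$ be distinct, let $e\ge0$, $\sigma\ge1/w$ and $N\le w$. Let $\Theta=\sum_{j=0}^M\phi_jz^j\ne0$, where $\phi_j\in\cL(NQ_0)$ and
$$\ord_{Q_0}\phi_j\ge-\sigma j-e-1,\qquad\ord_{Q_\infty}\phi_j\ge\sigma j.$$
If $\Theta$ has indices $J$ and $J'$ at $(Q,\zeta)$ and $(Q',\zeta')$, where $\zeta\zeta'\neq0$, then
$$\bigl((J-2e-3)^+\bigr)^2+\bigl((J'-2e-3)^+\bigr)^2\le2M(e+1)/w.$$
\end{lemma}
\begin{proof}
The quantity
$$\nu(\Theta)=\min_j(\ord_{Q_0}\phi_j+\sigma j)+\min_j(\ord_{Q_\infty}\phi_j-\sigma j)$$
is additive on products, and it is at most $0$ for polynomials with coefficients regular outside $Q_0$. Write $\Theta=\psi(z)\Theta_1$, where $\psi\in\Qbar[z]$ and $\Theta_1$ has no constant root. The coefficients of $\Theta_1$ lie in $\cL(NQ_0)$. If $\psi$ has $m$ non-zero roots, then $\nu(\psi)=-\sigma m$. Since $\nu(\Theta)\ge-e-1$, we get $\nu(\Theta_1)\ge-e-1$ and $m\le w(e+1)$. So the indices of $\Theta_1$ are at least $J-e-1$ and $J'-e-1$.

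By Gauss's lemma, the projective height over the function field is additive on products. It is at most $N$ for $\Theta_1$, and at least $1$ for each irreducible factor. So the roots of $\Theta_1$ have multiplicity at most $N$. A general linear combination $\Theta_2$ of the $(z\partial_z)^i\Theta_1$, $0\le i\le N$, is therefore prime to $\Theta_1$. Its coefficients are constant multiples of those of $\Theta_1$, it has the same degree $M_1\le M$, and its indices are at least $J-e-2$ and $J'-e-2$.

The resultant $R\neq0$ of $\Theta_1$ and $\Theta_2$ is regular outside $Q_0$. It is isobaric and homogeneous of degree $2M_1$ in the coefficients, so $\ord_{Q_0}R+\ord_{Q_\infty}R\ge-2M_1(e+1)$. Hence
$$\ord_QR+\ord_{Q'}R\le2M(e+1).$$

Put $b=\lfloor w(J-2e-2)\rfloor$ and suppose that $b>0$. The leading coefficient of $\Theta_1$ has order at most $e+1$ at $Q$. Thus $J-e-1\le e+1+M_1/w$, which gives $b\le M_1$. Write the Sylvester matrix in powers of $z-\zeta$, with two rows for each $0\le i<M_1$ and with columns $0\le l<2M_1$. The entry in position $(i,l)$ has order at $Q$ at least
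$$\frac{(b-l+i)^+}{w}\ge\frac{(2b-l)^+-(b-i)^+}{w}.$$
Summing over rows and columns gives $\ord_QR\ge b^2/w$. In all cases, then, $\ord_QR\ge w((J-2e-3)^+)^2$. The same argument applies at $Q'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Call a quantity \emph{controlled} if it is at most $E(X)$. Implied constants in this proof are absolute. We may enlarge $\cK$ and $S$ in a controlled way, and discard points of controlled height. Let $Y$ be the smooth projective model of $Z$, let $\Sigma$ be its set of points at infinity, and let $P$ be an $S$-integral point.

\textbf{Step 1: reduction to $|\Sigma|\ge3$.} If $|\Sigma|\le2$, then $\fg\ge1$. Choose a function $\vartheta$ whose divisor is three times a non-principal divisor. Its cube root defines an unramified cover of degree $3$, which has at least three points at infinity. Multiplying $\vartheta$ by cubes, we obtain $\vartheta_1,\vartheta_2$ and a relation $a_1\vartheta_1+a_2\vartheta_2=1$ in which all four functions are regular outside $\Sigma$. After enlarging $S$ independently of $P$, one of the $\vartheta_i(P)$ is a unit at each $v\notin S$, and $S$ contains the places above $3$. So $P$ lifts to the cover over an extension of degree at most $3$ that is unramified outside $S$. Such an extension has controlled discriminant.

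We may therefore assume that $\Sigma\subset Y(\cK)$ contains distinct points $Q_0,Q_1,Q_\infty$, and that $\lambda_{Q,v}(P)=0$ for $v\notin S$. Apply Lemma~\ref{lem:Weil} with $\phi=1$. For $i\in\{0,1,\infty\}$ put $\lambda_{i,v}=\lambda_{Q_i,v}(P)$ if this exceeds $c_v$, and $\lambda_{i,v}=0$ otherwise. At each $v$, at most one $\lambda_{i,v}$ is non-zero. Put $h_i=\sum n_v\lambda_{i,v}$. By Lemma~\ref{lem:Weil} it suffices to show that $h_1$ is controlled, and $|h_i/h_1-1|\le\delta$ as soon as $h_1\ge E(X+1/\delta)$. From now on we assume that $h_1$ exceeds each of the controlled bounds that arise.

Let $A$ be a large absolute multiple of $(\fg+1)^2$, and put
$$e=A^2,\qquad I=A^3,\qquad w=h_1/A^3,\qquad M=\lceil wA^4(1/2+1/A)\rceil.$$
Thus $M\ll Ah_1$.

\textbf{Step 2: an auxiliary unit.} We find an $S$-unit $\eta\neq1$ and a controlled $\tau\ge A^3$ such that, with $\sigma=\tau/h_1$,
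\begin{gather}
\sum_vn_v\bigl|\log|\eta|_v-\sigma(\lambda_{\infty,v}-\lambda_{0,v})\bigr|\le1,\label{eq:eta1}\\
\log|\eta-1|_v\le-\lambda_{1,v}/w\quad\text{whenever }\lambda_{1,v}>0.\label{eq:eta2}
\end{gather}
Put $\Delta=(h_\infty-h_0)/h_1$ and $\ell_v=(\lambda_{\infty,v}-\lambda_{0,v})/h_1-\Delta\one_v$, so that $\sum_{v\in S}n_v\ell_v=0$. By the usual bounds for class numbers and regulators, the logarithmic lattice of $S$-units has controlled covering radius $\rho$ (see \cite{BG}). For $j\in\N_0$ choose an $S$-unit $\eta_j$ with $|\log|\eta_j|_v-jA^3\ell_v|\le\rho$ for all $v\in S$.

If $jA^3|\Delta|\le1/2$ and $\lambda_{1,v}>0$, then $\eta_j$ lies in the annulus $|\log|z|_v|\le\rho+1$ of $\cK_v$. Divide each such annulus into pieces within which all quotients are at distance at most $\exp(-A^3[\cK:\Q])$ from $1$. Divide $[-\rho,\rho]^S$, which contains the vectors $(\log|\eta_j|_v-jA^3\ell_v)_v$, into cubes of side $1/(2|S|)$. The number of resulting boxes has a controlled bound $J$ that does not depend on $\Delta$. So we may assume that $JA^3|\Delta|\le1/2$. Two indices $j<j'\le J$ give the same box. Then $\eta=\eta_{j'}/\eta_j$ and $\tau=(j'-j)A^3$ satisfy \eqref{eq:eta1} and \eqref{eq:eta2}, because $\lambda_{1,v}/w\le A^3[\cK:\Q]$. Finally, \eqref{eq:eta1} shows that $\eta\ne1$.

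\textbf{Step 3: an auxiliary polynomial.} Put $a_j=\lceil\sigma j\rceil$ and $N=a_M+e$. Then $N\ll\tau A+e$ is controlled, so we may assume that $N\le w$. We look for
$$\Theta=\sum_{j=0}^M\phi_jz^j\neq0,\qquad\phi_j\in\cL((a_j+e)Q_0-a_jQ_\infty),$$
of index at least $I$ at $(Q_1,1)$. The number of unknowns is at least
$$(M+1)(e+1-\fg)\ge wA^6\Bigl(\frac12+\frac3{4A}\Bigr).$$
The number of equations is
$$\sum_{i=0}^{I-1}\lceil w(I-i)\rceil\le wA^6\Bigl(\frac12+\frac1{4A}\Bigr).$$
Each coefficient of these equations is a binomial coefficient $\binom jk\le2^M$ times an element of a set of controlled size and height. By \eqref{eq:siegel} there is a solution of height $O(A^2h_1)+E(X)$.

Let $\theta$ be the index of $\Theta$ at $(P,\eta)$. We have $2M(e+1)/w=A^6+O(A^5)$ and $(I-2e-3)^2=A^6+O(A^5)$. So Lemma~\ref{lem:Dyson} gives $\theta\ll A^{5/2}$.

\textbf{Step 4: the product formula.} By Riemann-Roch there is a derivation $\partial\ne0$ on $Y$ whose only pole is at $Q_0$, of order at most $3\fg$. We may assume that it does not vanish at $P$. Then for some $i,k\in\N_0$ with $i+k/w=\theta$ we have
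$$\xi=\sum_j\binom jk(\partial^i\phi_j)(P)\,\eta^j\ne0.$$
Fix a basis of $V=\cL((N+(3\fg+1)I)Q_0)$, and let $\|\cdot\|_v$ be the maximum norm of the coordinates. Apply Lemma~\ref{lem:Weil}(b) to bases of the subspaces of $V$ defined by order conditions at $Q_0,Q_1,Q_\infty$. This gives, for all $\phi\in V$,
\begin{equation}\label{eq:linearWeil}
\log|\phi(P)|_v\le\log\|\phi\|_v+c'_v-\sum_{l\in\{0,1,\infty\}}\ord_{Q_l}(\phi)\lambda_{l,v},
\end{equation}
where $\sum n_vc'_v$ is controlled. In what follows, $b_v$ collects $\max_j\log\|\phi_j\|_v$, terms like $c'_v$, a term $O(M)\one_v$, and $M$ times the error at $v$ in \eqref{eq:eta1}. Thus $\sum n_vb_v\le O(A^2h_1)+E(X)$.

Suppose that $\lambda_{1,v}=0$. By \eqref{eq:linearWeil} and \eqref{eq:eta1}, the factor $\eta^j$ offsets the pole and the zero of $\phi_j$, and we get
$$\log|\xi|_v\le b_v+(e+1+(3\fg+1)i)\lambda_{0,v}+i\lambda_{\infty,v}.$$
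Suppose that $\lambda_{1,v}>0$. Write $\Theta=\sum\chi_m(z-1)^m$, so that
$$\xi=\eta^k\sum_{m\ge k}\binom mk(\partial^i\chi_m)(P)(\eta-1)^{m-k}.$$
Since $\ord_{Q_1}\partial^i\chi_m\ge I-m/w-i$, \eqref{eq:linearWeil} and \eqref{eq:eta2} give
$$\log|\xi|_v\le b_v-(I-\theta)\lambda_{1,v}.$$
As $h_0,h_\infty\le2h_1$, the product formula yields $A^3h_1\le O((\fg+1)A^{5/2}h_1)+E(X)$. By the choice of $A$, it follows that $h_1$ is controlled.
\end{proof}

\section{Proof of Proposition~\ref{prop:small}}\label{sec:small}
We use potential theory on $\bP^1(\C)$ at archimedean places and on the Berkovich line at the others; see \cite{BR}. We often omit $v$ from the notation. Let $r_v$ be $\one_v$ plus the largest value of $\log|a|_v$ over the coefficients $a$ of $f$ and $g$. Let $G_f=\lim d_1^{-m}\log^+|f^{\circ m}|_v$. Then $G_f=\log^+|x|_v+O(r_v)$, and
\begin{equation}\label{eq:green}
G_f(x)=\log|x|_v+O(\one_v|x|_v^{-1/2})\qquad\text{if }\log|x|_v>cr_v.
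\end{equation}
For $t\ge0$, the equilibrium measure $\mu_t$ of $\{G_f\le t\}$ has potential
$$\int\log|x-x'|_v\,d\mu_t(x')=\max(G_f(x),t).$$
We write $\mu_f=\mu_0$, and we define $G_g$ and $\mu_g$ in the same way. For a probability measure $\nu$ on $\{G_f=t\}$, the number
$$\|\nu-\mu_t\|^2=t-\iint\log|x-x'|_v\,d\nu\,d\nu$$
is the Dirichlet integral of the potential of $\nu-\mu_t$.

\subsection{Two local estimates}
Let $b=b_{f,v}$ be the infimum of those $t>0$ for which $\{G_f\le t\}$ is connected. The set $\{G_f\le b\}$ is connected and has capacity $e^b$, so its diameter is at most $4^{\one_v}e^b$. It contains a fixed point of $f$ and all preimages of that point, and these preimages sum to $0$. Hence the coefficients $a$ of $f$ satisfy $\log^+|a|_v\ll b+\one_v+\log^+|1/d_1|_v$. Therefore
\begin{equation}\label{eq:rb}
\sum_vn_vr_v\ll1+\sum_vn_v(b_{f,v}+b_{g,v}).
\end{equation}

\begin{lemma}\label{lem:local}
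For $k\in\N$ there is $\gamma=\gamma(d,k)>0$ such that the following hold at every place and for every $t>0$.
\begin{itemize}
\item[(a)] If $R$ is a rational function with $|R|\le1$ on $\{G_f>t\}$ and $R\sim ax^{-k}$ at infinity, then $\log|a|\le(k+1)t-\gamma b$.
\item[(b)] If $\nu$ is a probability measure on $\{G_f=t\}$ carried by at most $k$ components of $\{G_f\le t\}$, then $\|\nu-\mu_t\|^2\ge\gamma b-t$.
\end{itemize}
\end{lemma}
\begin{proof}
In (a), the function $W=-\log|R|-k(G_f-t)$ is superharmonic on $\{G_f>t\}$, including at $\infty$. It is non-negative by the minimum principle. Put $w=W(\infty)=kt-\log|a|\ge0$. Both parts are now clear if $b=0$.

Suppose that $b>0$. Let $n$ be minimal with $2^n\ge2k$, and put $\tau=b/d_1^n$. The set $\{G_f\le b/d_1\}$ has at least two components, and $f$ maps each of them onto $\{G_f\le b\}$. By induction, $\{G_f\le\tau\}$ has at least $2^n$ components, each of $\mu_f$-mass at least $d^{-n}$. We take $\gamma=d^{-2n}/2$.

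For (a), choose such a component $U$ of mass $m\le1/(2k)$. We claim that $w\ge m\tau/2-t$, and we may assume that $t+w<\tau$. If $z$ is a finite zero of $R$ in $\{G_f>t\}$, then $W$ dominates the Green function with pole $z$, so $G_f(z)\le t+w$. For $t+w<s<\tau$, the integral $\int_UW\,d\mu_s$ lies between $0$ and $\int W\,d\mu_s=w$. By Green's formula it is an affine function of $s$, whose slope is $-km$ plus the number of poles minus the number of zeros of $R$ in $U$. This slope has absolute value at least $km$. Hence $km(\tau-t-w)\le w$, and the claim follows.

For (b) we may assume that $t<\tau$. Choose a component $U$ of $\{G_f\le\tau\}$ with $\nu(U)=0$, and let $m$ be its mass. Let $\chi=\tau-\max(G_f,t)$ on $U$ and $\chi=0$ elsewhere. Both $\int\chi\,d(\mu_t-\nu)$ and the Dirichlet integral of $\chi$ equal $m(\tau-t)$. By Cauchy-Schwarz, $\|\nu-\mu_t\|^2\ge m(\tau-t)$.
\end{proof}

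\subsection{Comparison of the Green functions}
Let $\rho$ be the largest value of $\ord_Q(y)/\ord_Q(x)$ over the common poles $Q$ of $x$ and $y$. Put $\rho=0$ if there is no common pole.

\begin{lemma}\label{lem:compare}
For every sufficiently large $M$ there are $\epsilon>0$ and $c_1$, depending also on $M$, with the following property. Suppose that more than $c_1$ points of $C(\Qbar)$ satisfy $\hh_f(x)+\hh_g(y)\le\epsilon H$. Then $H\ll\sum n_vr_v$. Moreover, there are $s_v>r_v/\sqrt M$ and $t_v>0$ such that
$$\sum n_vs_v\ll H/\sqrt M,\qquad\sum n_vt_v\ll H/M^3,$$
and such that, on $C$ and at every place $v$,
\begin{equation}\label{eq:GG}
G_g(y)\le\rho\,G_f(x)+t_v\qquad\text{whenever }G_f(x)>s_v.
\end{equation}
The implied constants do not depend on $M$.
\end{lemma}
\begin{proof}
Any $D^2+1$ points of $C$ determine $F$ up to a scalar. So Cramer's rule gives $h(F)\ll\epsilon H+\sum n_vr_v$, which proves the first assertion for small $\epsilon$.

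Scale $F$ so that its leading coefficient as a polynomial in $y$ is $\prod(x-\alpha_i)$. Put
$$\mathfrak m_v=\iint\log|F|_v\,d\mu_g(y)\,d\mu_f(x)=\sum_iG_f(\alpha_i)+\int\sum_{y:\,F(x,y)=0}G_g(y)\,d\mu_f(x).$$
Then $\mathfrak m_v\ge0$, and $\mathfrak m(C)=\sum n_v\mathfrak m_v$ does not depend on the scaling of $F$. We claim that $\mathfrak m(C)\ll H/M^4$.

Choose $m,n$ with $d_1^m,d_2^n\in[M^4,dM^4)$. Let $C'=\{F'=0\}$ be the image of $C$ under $f^{\circ m}\times g^{\circ n}$, let $\Delta$ be its degree, and let $e$ be the degree of $C\to C'$. The norm of $F$ under this self-map of $\bA^2$ is a scalar multiple of $(F')^e$. Hence $e\Delta\ll M^4$ and $e\,\mathfrak m(C')=d_1^md_2^n\,\mathfrak m(C)$. If $\epsilon\le M^{-4}$ and $c_1$ is large, then $C'$ contains $4\Delta^2+1$ points of height $O(H)$. By \eqref{eq:siegel}, some non-zero polynomial of degree at most $4\Delta$ and height $O(\Delta H)$ vanishes at them. By B\'ezout's theorem it is divisible by $F'$, so Gelfond's inequality gives $h(F')\ll\Delta H$. Since $\mathfrak m(C')\le h(F')+O(\Delta H)$, the claim follows.

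Now fix $v$ and consider
$$V(x)=\sum_{y:\,F(x,y)=0}\bigl(G_g(y)-\rho\,G_f(x)\bigr)^+.$$
On the basin $\{G_f>0\}$ the function $V+\sum\log|x-\alpha_i|$ is subharmonic, and it is continuous up to the boundary. By the choice of $\rho$, the function $V$ is bounded near $\infty$. By the Poisson-Jensen inequality, $V\le V^*$, where $V^*$ is the Poisson integral of the boundary values of $V$ plus the Green functions of the basin with poles at the $\alpha_i$. The function $V^*$ is non-negative and harmonic on $\{G_f>\mathfrak m_v\}$, including at $\infty$, and $V^*(\infty)=\mathfrak m_v$.

Let $s_v>r_v/\sqrt M+2\mathfrak m_v$, and choose $l$ with $M\le d_1^l<dM$. The sum of $V^*$ over the fibres of $f^{\circ l}$ is harmonic on $\{G_f>d_1^ls_v/2\}$. If $G_f(x)>s_v$, this domain contains the disc $\{|z|\ge|f^{\circ l}(x)|^{3/4}\}$ around $\infty$. Harnack's inequality on that disc gives $V^*(x)\le2d_1^l\,\mathfrak m_v$. So \eqref{eq:GG} holds for every $t_v>2dM\mathfrak m_v$. It remains to choose $s_v$ and $t_v$ close enough to their lower bounds.
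\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}
Let $M$ be large. Suppose that $C$ is not special and that the conclusions of Lemma~\ref{lem:compare} hold, both as stated and with $x$ and $y$ exchanged. We show that $M\ll1$, which proves the proposition.

\textbf{Case 1:} $x$ and $y$ have a common pole. Choose one, $Q$, with orders $p,q$ such that $q/p=\rho$. Choose $M_1=d_1^m$ and $M_2=d_2^n$ in $[M,dM)$, and put
$$u=\frac{g^{\circ n}(y)^{pM_1}}{f^{\circ m}(x)^{qM_2}}.$$
By \eqref{eq:GG} and \eqref{eq:green},
\begin{equation}\label{eq:ubound}
\log|u|_v\le pM_1M_2t_v+\one_v\qquad\text{whenever }G_f(x)>s_v.
\end{equation}
Let $Q'$ be a pole of $x$, of order $p'$. Then $u(Q')=0$ unless $Q'$ is a common pole with ratio $\rho$. In the latter case $u$ agrees with $u_{Q'}^{M_1M_2p/p'}$ to order at least $M>j_0$. Hence
\begin{equation}\label{eq:uexp}
u=u(Q')\bigl(1+M_1M_2\,a_{Q'}\,x^{-j(Q')/p'}+\cdots\bigr),
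\end{equation}
where $j(Q')\le j_0$ by Lemma~\ref{lem:special}, and $a_{Q'}\ne0$ has height $O(H)$.

Let $R(x)$ be the norm of $u-u(Q)$ from $\Qbar(C)$ to $\Qbar(x)$. Then $R\sim ax^{-k}$ at infinity, with $a\neq 0$ and $1\le k\le Dj_0$. By \eqref{eq:ubound} and Lemma~\ref{lem:local}(a),
\begin{equation}\label{eq:abound}
\log|a|_v\le c(M^2t_v+\one_v+s_v)-\gamma b_{f,v}.
\end{equation}
The product formula gives $\sum n_vb_{f,v}\ll1+H/\sqrt M$. By symmetry the same bound holds for $g$. So \eqref{eq:rb} gives $H\ll1+H/\sqrt M$, that is, $H\ll1$.

Now \eqref{eq:abound} gives $h(a)\ll1$, and \eqref{eq:ubound} gives $h(u(Q'))\ll1$ for every pole $Q'$ of $x$. By \eqref{eq:uexp}, $a$ is a positive power of $M_1M_2$ times a number of height $O(1)$. Hence $M\ll1$.

\textbf{Case 2:} $x$ and $y$ have no common pole. By \eqref{eq:GG} with $x$ and $y$ exchanged, and after doubling $t_v$, we have $G_f(x)<t_v$ on $Y$ whenever $G_g(y)>s_v$. Let $\alpha_1,\ldots,\alpha_k$ be the values of $x$ at the poles of $y$, counted with multiplicity, and put $A(x)=\prod(x-\alpha_i)$. The norm $R(y)$ of $A(x)$ from $\Qbar(C)$ to $\Qbar(y)$ satisfies $R\sim ay^{-l}$ at infinity, with $a\ne0$ and $1\le l\ll1$.

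Fix $v$. Let $\omega$ be the sum of the Green functions of $\{G_f<t_v\}$ with poles at the $\alpha_i$. Let $\nu$ be the average of the corresponding harmonic measures on $\{G_f=t_v\}$. The potential of $k\nu$ is $U=\log|A|+\omega$, and
$$\sum_iU(\alpha_i)=k\int\log|A|\,d\nu=k^2\bigl(t_v-\|\nu-\mu_{t_v}\|^2\bigr).$$
The function $\sum_{x:\,F(x,y)=0}\omega(x)$ of $y$ is non-negative and superharmonic on $\{G_g>s_v\}$. Near $\infty$ it equals $l\log|y|-\log|a|+\sum U(\alpha_i)+o(1)$. So it dominates $l(G_g-s_v)$, and letting $y\to\infty$ gives
$$\log|a|_v\le ls_v+k^2t_v-k^2\|\nu-\mu_{t_v}\|^2.$$
By the product formula,
\begin{equation}\label{eq:energy}
\sum_vn_v\|\nu-\mu_{t_v}\|^2\ll H/\sqrt M.
\end{equation}
Lemma~\ref{lem:local}(b) now gives $\sum n_vb_{f,v}\ll H/\sqrt M$. As in Case~1, symmetry and \eqref{eq:rb} give $H\ll1$.

We have $A\circ f\ne A^{d_1}$, because $f$ has no non-empty finite totally invariant subset of $\bA^1$. Hence $A/B_f^k=1+a'x^{-j}+\cdots$ with $a'\ne0$, $j\le kd_1$ and $h(a')\ll1$. At an archimedean place, the potential of $\nu-\mu_{t_v}$ equals $k^{-1}\log|A/B_f^k|$ on $\{\log|x|>c(r_v+t_v)\}$. Its Dirichlet integral over this region is $\gg|a'|_v^2\exp(-O(r_v+t_v))$. By convexity of the exponential function, the left side of \eqref{eq:energy} is $\gg1$. Hence $M\ll1$. \qed

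\section{Proof of Proposition~\ref{prop:gap}}\label{sec:gap}
Write $P_i=(x_i,y_i)$ for the given points, and put $T=m_L-m_0$. Suppose that $\hh_f(x_0)>c_2T^3H$ with $c_2$ large. By \eqref{eq:compare},
\begin{equation}\label{eq:ratio}
d_2^{n_j-n_i}\asymp d_1^{m_j-m_i}\qquad\text{for all }i,j.
\end{equation}
As $L$ is at our disposal, we may keep only $3D+1$ of the points, starting with $P_0$, so that the consecutive differences of the $m_i$, and of the $n_i$, exceed any prescribed constant. All differences of the $n_i$ are $O(T)$.

\subsection{Choice of a place}
Let $\Sigma\subset Y$ be the set of poles of $x$. To each $Q\in\Sigma$ we attach a non-zero function $\phi_Q$ vanishing at $Q$. If $y$ is regular at $Q$, put $\phi_Q=y-y(Q)$. Otherwise let $\phi_Q$ be the rational function obtained from $u_Q/u_Q(Q)-1$ by truncating $B_f$ and $B_g$ after $j_0+1$ terms. By Lemma~\ref{lem:special}, it has order $j(Q)\le j_0$ at $Q$.

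For each set of four of our indices, choose integers $l_i$, not all zero, with $\log^+|l_i|\ll T$ and
\begin{equation}\label{eq:relation}
\sum l_i=\sum l_id_1^{m_i}=\sum l_id_2^{n_i}=0.
\end{equation}
Let $\kappa_v$ be the sum of the following non-negative quantities, in which $\zeta$ runs over the finite values of $y$ on $\Sigma$:
\begin{itemize}
\item[(i)] $r_v$, $\log^+|1/d!|_v$, $\log^+|\zeta|_v$, and the constants $c_v$ of Lemma~\ref{lem:Weil} for $x$ and the $\phi_Q$;
\item[(ii)] $\log^+|1/l|_v$, where $l$ is one of the non-zero $l_i$ or one of the $n_j-n_i$ with $i<j$;
\item[(iii)] $d_1^{m_i-m_j}\log^+|g^{\circ(n_j-n_i)}(\zeta)-\zeta|_v^{-1}$, for those $i<j$ for which the difference is non-zero;
\item[(iv)] if $\zeta$ is periodic with period dividing some $n_j-n_i\neq0$, the numbers $\log^+|1/a|_v$, where $a$ is the first non-zero Taylor coefficient of $g-g(\zeta')$ at a point $\zeta'$ of its cycle.
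\end{itemize}
We have $h(g^{\circ k}(\zeta))\ll d_2^kH$, and periodic points have height $O(H)$. Using \eqref{eq:ratio}, we find that $\sum n_v\kappa_v\ll TH$. Since $\hh_f(x_0)=\sum n_vG_{f,v}(x_0)$, there is a place $v$ with
\begin{equation}\label{eq:place}
G_f(x_0)>c_*T^2\kappa_v,
\end{equation}
where $c_*$ can be made arbitrarily large by increasing $c_2$. We fix this place, write $\kappa=\kappa_v$, and write $a\lesssim a'$ if $|a|_v\le\exp(O(T^2\kappa))|a'|_v$.

We have $\log|x_i|=d_1^{m_i-m_0}G_f(x_0)+O(\kappa)$. By Lemma~\ref{lem:Weil}(b), each $P_i$ has $\lambda_{Q,v}(P_i)>c_v$ for some $Q\in\Sigma$. As $|\Sigma|\le D$, four of the points share the same $Q$. Renumber them $P_1,\ldots,P_4$ in increasing order. Lemma~\ref{lem:Weil}(a) gives
\begin{equation}\label{eq:Lambda}
\log|\phi_Q(P_i)|=-\Lambda_i+O(\kappa),\qquad\Lambda_i=\frac{\ord_Q\phi_Q}{|\ord_Qx|}\,d_1^{m_i-m_0}G_f(x_0).
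\end{equation}
Here $\Lambda_{i+1}\ge4\Lambda_i$, and by \eqref{eq:place} the errors hidden in $\lesssim$ are small compared with $\Lambda_1$.

\subsection{The case of a common pole}
Suppose that $y$ has a pole at $Q$. The series $B_f(z)$ and $B_g(z)$ converge for $\log|z|>c\kappa$, and their $k$-th coefficients have absolute value at most $e^{ck\kappa}$ (see \cite[Chapter~2]{FG}). So the formula defining $u_Q$ can be evaluated at $P_i$. The value is $u_Q(Q)(1+\varepsilon_i)$, where $\log|\varepsilon_i|=-\Lambda_i+O(\kappa)$ by \eqref{eq:Lambda}.

We have $B_f(x_i)=B_f(x_1)^{d_1^{m_i-m_1}}$, and similarly for $g$. Thus \eqref{eq:relation} gives
$$\prod_{i=1}^4(1+\varepsilon_i)^{l_i}=1.$$
Now $(1+\varepsilon_i)^{l_i}-1-l_i\varepsilon_i\lesssim\varepsilon_i^2$, and $1\lesssim l_i\lesssim1$ when $l_i\neq0$, by (ii). For the first $i$ with $l_i\ne0$ we obtain $\varepsilon_i\lesssim e^{-2\Lambda_i}$, a contradiction.

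\subsection{The remaining case}
Suppose that $\zeta=y(Q)$ is finite. Put $\varepsilon_i=y_i-\zeta$, so that $\log|\varepsilon_i|=-\Lambda_i+O(\kappa)$. For $i=1,2,3$ put
$$k_i=n_{i+1}-n_i,\qquad g_i(z)=g^{\circ k_i}(\zeta+z)-\zeta=\delta_i+\theta_iz+\cdots.$$
Then $g_i(\varepsilon_i)=\varepsilon_{i+1}$. Since $G_g(y_4)\ll\kappa$, the orbit from $y_1$ to $y_4$ stays in a disc of radius $e^{c\kappa}$, on which $g$ has Lipschitz constant at most $e^{O(\kappa)}$. By Cauchy's estimates there is $B=\exp(O(T\kappa))$ such that
\begin{equation}\label{eq:Taylor}
|\theta_i|\le B,\qquad|g_i(z)-\delta_i-\theta_iz|\le B|z|^2\quad\text{for }|z|\le1/B.
\end{equation}
In particular $\delta_i\lesssim\varepsilon_i$.

We claim that $\delta_i\ne0$. Otherwise $\zeta$ is periodic. Let $e$ be the local degree of $g^{\circ k_i}$ at $\zeta$. Using (iv) at each of the $k_i$ steps, we get
$$-\log|\varepsilon_{i+1}|\le e\bigl(-\log|\varepsilon_i|+O(T\kappa)\bigr).$$
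So $d_2^{k_i}\ll e$ by \eqref{eq:ratio}. But $g$ has at most one finite totally ramified point, and that point is not fixed, because $g$ is disintegrated. Hence $e\le d_2^{k_i}(1-1/d)^{\lfloor k_i/2\rfloor}$. As $k_i$ is large, this proves the claim. By (iii) and \eqref{eq:place} it follows that
\begin{equation}\label{eq:Liouville}
\log|\delta_i|\ge-\kappa\Lambda_{i+1}/\Lambda_i\ge-\Lambda_{i+1}/4.
\end{equation}

The maps $g_1$ and $g_2$ commute, so $g_2(\delta_1)=g_1(\delta_2)$. By \eqref{eq:Taylor} and \eqref{eq:Liouville},
$$\theta_2-1\lesssim\max(|\delta_1|,|\delta_2/\delta_1|)\lesssim e^{-\Lambda_1}.$$
Thus $g_2$ is close to the translation by $\delta_2$. Iterating \eqref{eq:Taylor} gives
$$g_2^{\circ k_3}(0)-k_3\delta_2\lesssim e^{-\Lambda_1}|\delta_2|,\qquad g_3^{\circ k_2}(0)\lesssim\delta_3.$$
But $g_2^{\circ k_3}=g_3^{\circ k_2}$, and $1\lesssim k_3$ by (ii). Hence $\delta_2\lesssim\delta_3\lesssim e^{-\Lambda_3}$, which contradicts \eqref{eq:Liouville}. \qed

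\section{Proof of Proposition~\ref{prop:effective} and Theorem~\ref{thm:key}}\label{sec:key}
In this section $\Gamma=\cO_f(\alpha)\times\cO_g(\beta)$.

\begin{proof}[Proof of Proposition~\ref{prop:effective}]
Let $k_0$ be as in Lemma~\ref{lem:hyperbolic}. Let $\cK$ be generated by the given data and by the coefficients of normalized equations of the components of $(f^{\circ k_0}\times g^{\circ k_0})^{-1}(C)$. Let $S$ consist of the archimedean places and the places at which $\alpha$, $\beta$ or a coefficient of $f$ or $g$ is not integral. The degree and discriminant of $\cK$, the primes below $S$ and the heights of the components are bounded by a tower function of $X$.

Let $(f^{\circ m}(\alpha),g^{\circ n}(\beta))\in C$. If $\min(m,n)<k_0$, its height is $O(X)$ by \eqref{eq:compare}. Otherwise $(f^{\circ(m-k_0)}(\alpha),g^{\circ(n-k_0)}(\beta))$ is an $S$-integral point on a hyperbolic component, and Theorem~\ref{thm:integral} applies.
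\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Enlarge $c_2$ so that $\hh_f(x)\asymp\hh_g(y)$ for the points of $C$ with $\hh_f(x)\ge c_2H$.

\textbf{Step 1: points of moderate height.} There is $c_3$ such that, for any non-special triple and any $\alpha,\beta$ over $\Qbar$, at most $c_3$ points of $C\cap\Gamma$ have $\hh_f(x)<c_2H$. Indeed, by Proposition~\ref{prop:small} and \eqref{eq:compare}, all but $c_1$ of these points have a coordinate of canonical height between $\epsilon H/2$ and $cH$. An orbit has $O(1)$ elements in that range, and each coordinate is at most $D$-to-one on $C$. In particular,
\begin{equation}\label{eq:wander}
|C\cap\Gamma|>c_3\quad\Longrightarrow\quad\alpha\text{ is not preperiodic.}
\end{equation}

\textbf{Step 2: growth of the times.} Suppose that the theorem fails, and let $R$ be a large integer. Non-speciality is a constructible condition over $\Q$ by Lemma~\ref{lem:special}. So is the condition that finitely many given pairs of times yield distinct points of $C$. Hence there are examples over $\Qbar$ with $|C\cap\Gamma|$ arbitrarily large.

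In such an example, discard the points of Step~1, pass to a subsequence of bounded step, and take the first remaining point as $(\alpha,\beta)$. We obtain distinct points
$$P_i=(f^{\circ m_i}(\alpha),g^{\circ n_i}(\beta))\in C,\qquad0\le i\le R,$$
with $0=m_0<\cdots<m_R$, $0=n_0<\cdots<n_R$, $n_i\ll m_i$ and $\hh_f(\alpha)\ge c_2H$. Proposition~\ref{prop:gap}, applied to $P_i,\ldots,P_{i+L}$, gives
\begin{equation}\label{eq:tower}
m_{i+L}\ge2^{m_i/3}\qquad\text{for }0\le i\le R-L.
\end{equation}
From now on the integers $m_i$ and $n_i$ are fixed, and the other data vary.

\textbf{Step 3: specialization.} For $c_3\le j\le R$, let $W_j$ be the set of all $(f,g,F,\alpha,\beta)$ such that the triple is not special, the points $P_0,\ldots,P_j$ defined by the formula above lie on $C$, and $P_0,\ldots,P_{c_3}$ are distinct. These are non-empty constructible sets of bounded dimension, and $W_{j+1}$ is closed in $W_j$. The set $W_j$ is defined over $\Q$ by a formula of length polynomial in $m_j$.

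Suppose that $j<j'$ and $\dim W_j=\dim W_{j'}$. Then some component of $W_j$ of maximal dimension is contained in $W_{j'}$. By Lemma~\ref{lem:QE}, it contains a point whose degree and height are at most $E_1(m_j)$. Here and below the $E_i$ are tower functions depending only on $d$ and $D$.

Consider the data given by this point. Since $P_{j'}\in C$, Proposition~\ref{prop:effective} bounds the height of $f^{\circ m_{j'}}(\alpha)$. So all the $f^{\circ m}(\alpha)$ with $m\le m_{j'}$ have degree and height at most $E_2(m_j)$. They are distinct by \eqref{eq:wander}. Counting algebraic numbers of bounded degree and height, we obtain
$$m_{j'}\le E_3(m_j).$$

By \eqref{eq:tower} there is a constant $L'$ such that $m_{j+L'}>E_3(m_j)$ whenever $j+L'\le R$. Hence $\dim W_{j+L'}<\dim W_j$ for $c_3\le j\le R-L'$. This bounds $R$ in terms of $d$ and $D$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
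Constants may now depend on $n$. The case $n=1$ is trivial, so let $n\ge2$. We may assume that the $f_i$ are monic and centered. For $j\ge2$ let $C_j$ be the closure of the projection of $C$ to the coordinates $(x_1,x_j)$.

\textbf{Case 1:} some $(f_1,f_j,C_j)$ is not special. Then $C$ is not invariant. The projection $C\to C_j$ is at most $D$-to-one, so Theorem~\ref{thm:key} gives $|C\cap\Gamma|\ll1$.

\textbf{Case 2:} all these triples are special. By Lemma~\ref{lem:special}(b), after taking common multiples of the exponents, there is a bounded $\mathbf a\in\N^n$ such that $\Phi=\varphi^{\mathbf a}$ has the following property: for each $j$, the projection of $\Phi^{\circ k}(C)$ to $(x_1,x_j)$ has the same closure for all $k\ge1$. Only $O(1)$ transverse curves have these projections, as one sees on the generic fibre of $x_1$. After replacing $\Phi$ by a bounded iterate, the curve $C'=\Phi(C)$ satisfies $\Phi(C')=C'$.

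The numbers $(\deg f_i)^{a_i}$ all equal the degree of $\Phi$ on $C'$. For the same reason, any $\mathbf a'$ with $\varphi^{\mathbf a'}(C)=C$ is proportional to $\mathbf a$. So $C$ is invariant if and only if $C=C'$.

Put $\Omega=(C\cup C')\cap\Gamma$, so that $\Phi(\Omega)\subset C'\cap\Gamma\subset\Omega$. Each coordinate is $O(1)$-to-one on $\Omega$. At most $2a_i$ elements of $\cO_{f_i}(\alpha_i)$ have the same image under $f_i^{\circ a_i}$ as another element. Hence $\Phi$ is injective on the complement of $O(1)$ points of $\Omega$.

Let $\Omega_m$ be the finite set of points of $\Omega$ whose first coordinate is $f_1^{\circ k}(\alpha_1)$ for some $k\le m$. Then $\Phi(\Omega_m)\subset\Omega_{m+a_1}$, and both of these sets have $|\Omega_m|+O(1)$ elements. Letting $m\to\infty$, we get
$$|\Omega\setminus\Phi(\Omega)|\ll1.$$

If $C\ne C'$, then $C\cap\Gamma\subset(C\cap C')\cup(\Omega\setminus\Phi(\Omega))$, and B\'ezout's theorem gives (a).

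Suppose that $C=C'$. If $\alpha_1$ is not preperiodic, every backward chain in $\Omega$ terminates, so the orbits of the points of $\Omega\setminus\Phi(\Omega)$ cover $\Omega$. If $\alpha_1$ is preperiodic, then $\Omega$ is finite, and the points not covered are periodic. Fix $a_1$ consecutive points of the cycle of $f_1$ in $\cO_{f_1}(\alpha_1)$. Every cycle of $\Phi$ in $\Omega$ contains a point whose first coordinate is one of them, so there are $O(1)$ cycles. This proves (b). \qed

\section{Proof of Theorem~\ref{thm:DML}}
We may assume that $C$ is irreducible. An intersection of arithmetic progressions is empty or an arithmetic progression. The same is true of the set of times at which an orbit passes through a given point. So we may delete the coordinates that are constant on $C$, and assume that $C$ is transverse. Theorem~\ref{thm:main}(a) then settles the case in which $C$ is not invariant.

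Suppose that $C$ is invariant, and let $\mathbf a$ be as in Theorem~\ref{thm:main}(b). Fix a point $P=(f_i^{\circ m_i}(\alpha_i))_i$ of $\Gamma$. It suffices to show that the set of $m$ for which $\varphi^{\circ m}(\alpha)=(\varphi^{\mathbf a})^{\circ k}(P)$ for some $k\in\N_0$ is a union of at most $2^n$ arithmetic progressions.

Equality holds in the $i$-th coordinate exactly when one of the following holds:
\begin{itemize}
\item[(i)] $m=m_i+ka_i$;
\item[(ii)] $\alpha_i$ is preperiodic, with tail length $t_i$ and period $\ell_i$, and the integers $m$ and $m_i+ka_i$ are at least $t_i$ and congruent modulo $\ell_i$.
\end{itemize}
Choose one alternative for each $i$. If (i) is chosen at least once, then $k$ is an increasing affine function of $m$. All the conditions become lower bounds, congruences or linear equations for $m$, and they define an arithmetic progression or the empty set.

If (ii) is always chosen, then $k$ may be increased by any multiple of $\prod\ell_i$, so the lower bounds on $k$ impose no condition. The admissible $m$ are those elements of a coset of a subgroup of $\Z$ that exceed a fixed bound, or there are none. This is again an arithmetic progression or the empty set, and Theorem~\ref{thm:DML} follows. \qed

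\begin{thebibliography}{99}
\bibitem{BC} A.~Baker and J.~Coates, \emph{Integer points on curves of genus $1$}, Proc. Cambridge Philos. Soc. \textbf{67} (1970), 595--602.
\bibitem{BR} M.~Baker and R.~Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.
\bibitem{BGS} J.~Bell, D.~Ghioca and M.~Satriano, \emph{Dynamical uniform bounds for fibers and a gap conjecture}, arXiv:1906.08683.
\bibitem{Bom} E.~Bombieri, \emph{Effective Diophantine approximation on $\Gm$}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{20} (1993), 61--89.
\bibitem{BG} Y.~Bugeaud and K.~Gy\H{o}ry, \emph{Bounds for the solutions of unit equations}, Acta Arith. \textbf{74} (1996), 67--80.
\bibitem{CG} A.~L.~Chistov and D.~Yu.~Grigor'ev, \emph{Complexity of quantifier elimination in the theory of algebraically closed fields}, Lecture Notes in Comput. Sci. 176, Springer, 1984, 17--31.
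\bibitem{DP} S.~David and P.~Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{28} (1999), 489--543.
\bibitem{DKY} L.~DeMarco, H.~Krieger and H.~Ye, \emph{Common preperiodic points for quadratic polynomials}, arXiv:1911.02458.
\bibitem{DGH} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell-Lang for curves}, Ann. of Math. \textbf{194} (2021), 237--298.
\bibitem{GmA1} \emph{Dynamical Mordell-Lang conjecture for endomorphisms of $\Gm\times\bA^1$}, preprint, arXiv:2612.50237.
\bibitem{ESS} J.-H.~Evertse, H.~P.~Schlickewei and W.~M.~Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. \textbf{155} (2002), 807--836.
\bibitem{FG} C.~Favre and T.~Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Ann. of Math. Stud. 214, Princeton Univ. Press, 2022.
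\bibitem{GN} D.~Ghioca and K.~D.~Nguyen, \emph{Dynamics of split polynomial maps: uniform bounds for periods and applications}, arXiv:1510.05016.
\bibitem{GTZ1} D.~Ghioca, T.~J.~Tucker and M.~E.~Zieve, \emph{Intersections of polynomial orbits, and a dynamical Mordell-Lang conjecture}, Invent. Math. \textbf{171} (2008), 463--483.
\bibitem{GTZ2} D.~Ghioca, T.~J.~Tucker and M.~E.~Zieve, \emph{Linear relations between polynomial orbits}, Duke Math. J. \textbf{161} (2012), 1379--1410.
\bibitem{GY} C.~Gong and J.~W.~Yap, \emph{Non-Archimedean rigidity and uniformity for common preperiodic points}, arXiv:2607.19252.
\bibitem{Hei} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.
\bibitem{JY} Z.~Ji and J.~W.~Yap, \emph{Non-Archimedean rigidity and the uniform dynamical Manin-Mumford for $(\bP^1)^n$}, arXiv:2610.40152.
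\bibitem{Kuh} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, preprint, 2021.
\bibitem{MaSc} N.~M.~Mavraki and H.~Schmidt, \emph{On the dynamical Bogomolov conjecture for families of split rational maps}, Duke Math. J. \textbf{174} (2025).
\bibitem{MS} A.~Medvedev and T.~Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. \textbf{179} (2014), 81--177.
\bibitem{Mil} J.~Milnor, \emph{On Latt\`es maps}, in Dynamics on the Riemann sphere, Eur. Math. Soc., 2006, 9--43.
\bibitem{OS} A.~Ostafe and M.~Sha, \emph{On the quantitative dynamical Mordell-Lang conjecture}, J. Number Theory \textbf{156} (2015), 161--182.
\bibitem{Pak} F.~Pakovich, \emph{On intersections of orbits of rational functions}, arXiv:2612.39473.
\bibitem{SY} S.~Saleh and J.~W.~Yap, \emph{Degree growth of iterates of curves and likely intersections}, arXiv:2609.20580.
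\bibitem{Voj} P.~Vojta, \emph{Dyson's lemma for products of two curves of arbitrary genus}, Invent. Math. \textbf{98} (1989), 107--113.
\bibitem{Xie} J.~Xie, \emph{The dynamical Mordell-Lang conjecture for polynomial endomorphisms of the affine plane}, Ast\'erisque \textbf{394} (2017).
\bibitem{XYZ} J.~Xie, S.~Yang and A.~Zheng, \emph{Dynamical Mordell-Lang conjecture for split self-maps of affine curve times projective curve}, arXiv:2602.08608.
\bibitem{ZM} M.~E.~Zieve and P.~M\"uller, \emph{On Ritt's polynomial decomposition theorems}, arXiv:0807.3578.
\end{thebibliography}
\end{document}
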